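\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,mathrsfs}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[equation]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
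\newcommand{\sH}{\mathsf{H}}

\begin{document}

\title[Splitting the de Rham complex of the Drinfeld space]{Splitting the de Rham complex of the Drinfeld space with representations of finite length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite extension of $\mathbb{Q}_p$ and let $\Omega^\bullet$ be the complex of global differential forms on the Drinfeld space of dimension $n-1$ over $K$. Its terms are dual to admissible locally analytic representations of $\GL_n(K)$ of finite length. We prove, for all $n$ and $K$, that $\Omega^\bullet$ is isomorphic to the direct sum of its shifted cohomology groups in the bounded derived category of such duals. This solves a problem raised by Breuil and Qian, who constructed a section in the top degree. We also show that every splitting in the derived category of abstract modules over the distribution algebra comes from the finite length category. The proof constructs a finite resolution of $\Omega^0$ by equivariant $\cD$-modules on $\bP^{n-1}$ whose de Rham cohomology is concentrated in the middle degree.
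\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}\label{sec: intro}

Let $p$ be a prime number, let $\mathbb{Q}_p\subseteq K\subseteq E$ be finite extensions and let $n\geq2$. We write $G:=\GL_n(K)$, and $D(G)$ for the algebra of $E$-valued locally $K$-analytic distributions on $G$. The Drinfeld space $\bH$ is the complement of the $K$-rational hyperplanes in $\bP^{n-1}$. It is a Stein space, so its de Rham cohomology is computed by the complex
$$\Omega^\bullet=[\Omega^0\rightarrow\Omega^1\rightarrow\cdots\rightarrow\Omega^{n-1}],\qquad \Omega^k:=\Gamma(\bH,\Omega^k_{\bH})\otimes_KE.$$
Schneider and Stuhler \cite{SS91} proved that each $H^k(\Omega^\bullet)$ is dual to a smooth generalized Steinberg representation. By work of Schneider--Teitelbaum \cite{ST02b}, Pohlkamp \cite{Po04} and Orlik \cite{Or08}, each $\Omega^k$ lies in the abelian category $\cC$ of finite length coadmissible $D(G)$-modules whose simple constituents are dual to Orlik--Strauch representations \cite{OS15}.

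Schraen \cite[Theorem 6.1]{Schr11}, using results of Dat \cite{Dat06} and Orlik \cite{Or05}, showed that $\Omega^\bullet$ splits in the derived category of \emph{all abstract} $D(G)$-modules. Such splittings are used to define Frobenius operators and higher $\mathscr{L}$-invariants in \cite{Schr11} and \cite{Qi25}. The argument gives no control on the modules that realize the splitting, because a class in a higher $\Ext$-group of $\cC$ could be non-zero and still vanish among abstract modules. In \cite[\S1.1]{BQ24}, Breuil and Qian raise the problem of producing a splitting in the derived category of finite length coadmissible modules, and describe it as ``seriously challenging''. For $n=2$ one obtains it from a branch of the $p$-adic logarithm. For general $n$, a main result of \cite{BQ24} is a section $H^{n-1}(\Omega^\bullet)[1-n]\rightarrow\Omega^\bullet$ in the top degree. Degree $0$ is trivial. To our knowledge the intermediate degrees were open for general $n$. We treat all degrees.

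\begin{theo}[Theorem \ref{theo: main}]\label{theo: intro main}
For all $n$, $K$ and $E$ there is an isomorphism
$$\Omega^\bullet\cong\bigoplus_{k=0}^{n-1}H^k(\Omega^\bullet)[-k]$$
in $D^b(\cC)$ which induces the identity on cohomology. In particular, $\Omega^\bullet$ splits in the bounded derived category of finite length coadmissible $D(G)$-modules.
\end{theo}

\subsection{An acyclic resolution}\label{subsec: intro resolution}

Except in Theorems \ref{theo: intro main} and \ref{theo: main}, we assume that $E$ contains a fixed square root of the cardinality of the residue field of $K$. For $J\subseteq[1,n-1]$ let $v_J$ be the corresponding smooth generalized Steinberg representation. Thus $v_\varnothing$ is the Steinberg representation and $v_{[1,n-1]}$ is trivial.

We regard $\Omega^0$ as a module over the ring of global differential operators on $\bP^{n-1}$. On the objects of $\cC$ that are modules over this ring, we define an exact functor $\DR$ with values in bounded complexes of $\cC$. It sends $\Omega^0$ to $\Omega^\bullet[n-1]$, up to quasi-isomorphism. So it is enough to resolve the single module $\Omega^0$.

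\begin{theo}[Propositions \ref{prop: resolution} and \ref{prop: acyclic}]\label{theo: intro resolution}
There is an exact sequence
$$0\rightarrow T^{1-n}\rightarrow\cdots\rightarrow T^{-1}\rightarrow T^0\rightarrow\Omega^0\rightarrow0$$
in $\cC$ such that each $\DR(T^{-i})$ is defined and has cohomology only in degree $0$. This cohomology is dual to a smooth representation of $\mathrm{PGL}_n(K)$. For $i=0$ the representation is $v_\varnothing^{\oplus n}$. For $i\geq1$ its constituents are $v_{[1,i-1]}$ and $v_{[1,i]}$, each with multiplicity $n-i$.
\end{theo}

Hence $\Omega^\bullet$ is isomorphic in $D^b(\cC)$ to a complex of duals of smooth representations, and that complex is easy to split. The module $T^{-i}$ is built from explicit Orlik--Strauch modules indexed by the intervals $[a,b]\subseteq[i+1,n]$. It is determined up to isomorphism by extension classes between neighbouring intervals.

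\begin{rema}
For $n=2$, the module $T^0$ is the three step module written $\mathrm{SP}'^\vee$\,---\,$1$\,---\,$\mathrm{SP}^\vee$ in \cite[\S1.1]{BQ24}. In general it should be compared with the module $\widetilde\Omega^0$ of \cite{BQ24}, although we neither prove nor use an identification. The shape of $T^0$ is modelled on Beilinson's maximal extension \cite{Bei87}, on tilting perverse sheaves \cite{BBM04}, and on Boyer's description of nearby cycles \cite{Boy09}.
\end{rema}

\subsection{Derived objects and Yoneda extensions}\label{subsec: intro yoneda}

The splitting of $\Omega^\bullet$ is not unique, and the choice matters for $\mathscr{L}$-invariants. Every choice can be made within $\cC$.

\begin{coro}[Corollary \ref{coro: all}]
Every splitting of $\Omega^\bullet$ in the bounded derived category of abstract $D(G)$-modules is the image of a splitting in $D^b(\cC)$. The classes in $\Ext^{n-1-k}_{D(G)}(\Omega^{n-1},H^k(\Omega^\bullet))$ defined by a splitting are represented by exact sequences in $\cC$.
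\end{coro}

The central step of the construction is Proposition \ref{prop: cup}: cup product with a fixed extension identifies an $\Ext^1$ with an $\Ext^2$. For $\GL_3(\mathbb{Q}_p)$, Qian \cite{Qi21} used an isomorphism of this kind to represent Schraen's dilogarithm class by a complex of finite length representations. Square-shaped extensions like ours occur in \cite{Bre19}, \cite{Qi21} and \cite{BQ24}. Our bounds on $\Ext$-groups use the Bruhat filtration, as do \cite{Koh11}, \cite{Schr11} and \cite[\S4]{BQ24}. We prove the form that we need.

\subsection{Sketch of content}

Section \ref{sec: prelim} fixes notation, states the results that we quote and defines the standard modules. Section \ref{sec: DR} constructs the functor $\DR$. Section \ref{sec: ext I} gives upper bounds for the $\Ext$-groups between standard modules. Section \ref{sec: ext II} constructs extension classes and uses $\DR$ to show that their products attain these bounds. Section \ref{sec: key} proves Theorem \ref{theo: intro resolution}, and Section \ref{sec: splitting} deduces the splitting.

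\section{Preliminary}\label{sec: prelim}

\subsection{Locally analytic representations}\label{subsec: locan}

Lie algebras of $K$-analytic groups are denoted by gothic letters and have coefficients extended to $E$. We write $(-)^\vee$ for the continuous dual. Smooth representations carry the finest locally convex topology, so for them this is the full dual. The symbols $\Hom$ and $\Ext^m$ applied to $D(G)$-modules refer to the category of abstract modules. Yoneda products are written as compositions.

Coadmissible modules form an abelian subcategory, in which all morphisms are continuous \cite{ST03}. It is stable under extensions (see the proof of \cite[Lemme 2.1.1]{Bre19}). Hence so is $\cC$.

Let $P$ be a parabolic subgroup containing the upper triangular matrices, with Levi quotient $L$ and modulus character $\delta_P$. Let $\cO^{\fp}_{\rm alg}$ be the category of finitely generated $U(\fg)$-modules on which the action of $\fp$ integrates to an algebraic action of $P$. For $M\in\cO^\fp_{\rm alg}$ and a smooth representation $\sigma$ of $L$ of finite length, the Orlik--Strauch representation is
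$$\mathcal{F}_P^G(M,\sigma)=\Hom_{(\fg,P)}\big(M,C^{\rm an}(G,\sigma)\big).$$
Here $\fg$ acts on functions by right derivatives, $P$ acts by $(p\phi)(g)=\sigma(p)\phi(gp)$, and $G$ acts by left translation. We use the normalized dual
$$\bF_P(M,\sigma):=\mathcal{F}_P^G(M,\sigma\delta_P^{1/2})^\vee .$$
We write $i_L^G$ for normalized smooth induction. The following properties are proved in \cite{OS15}.
\begin{itemize}
\item[(F1)] $\bF_P(M,\sigma)$ lies in $\cC$. It is exact and covariant in $M$, and exact and contravariant in $\sigma$.
\item[(F2)] If $Q\subseteq P$ has Levi quotient $L'$ and $M\in\cO^\fp_{\rm alg}$, then $\bF_Q(M,\sigma)\cong\bF_P(M,i_{L'}^L\sigma)$ functorially. In particular $\bF_P(E,\sigma)\cong(i_L^G\sigma)^\vee$.
\item[(F3)] If $F$ is a finite dimensional algebraic representation of $P$, then $\mathcal{F}_P^G(U(\fg)\otimes_{U(\fp)}F,\sigma)$ is the locally analytic induction of $F^\vee\otimes\sigma$.
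\end{itemize}
For $g\in G$, $m\in M$ and $\xi\in\sigma^\vee$, let $[g,m,\xi]\in\bF_P(M,\sigma)$ be the form $f\mapsto\xi(f(m)(g))$. These forms span a dense subspace. They satisfy
\begin{equation}\label{eq: symbols}
g'[g,m,\xi]=[g'g,m,\xi],\qquad x[1,m,\xi]=[1,xm,\xi]\qquad(g'\in G,\ x\in U(\fg)).
\end{equation}
For a finite dimensional algebraic representation $F$ of $G$, the usual tensor identity for $C^{\rm an}(G,\sigma)$ gives an isomorphism
\begin{equation}\label{eq: tensor}
\bF_P(F\otimes M,\sigma)\xrightarrow{\sim}F\otimes\bF_P(M,\sigma),\qquad[g,v\otimes m,\xi]\mapsto gv\otimes[g,m,\xi].
\end{equation}
So $F\otimes-$ is an exact endofunctor of $\cC$.

\subsection{Formal properties}

A module with a finite decreasing filtration has graded pieces $N_s=\gr^s$ and extension classes $\varepsilon_s\in\Ext^1(N_s,N_{s+1})$. We call it a \emph{realization} of $(N_s,\varepsilon_s)_s$. The following obstruction argument is standard.

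\begin{lemm}\label{lemm: glue}
\begin{enumerate}
\item Let $(N_s)_s$ be modules, almost all zero, and let $\varepsilon_s\in\Ext^1(N_s,N_{s+1})$. Suppose that $\varepsilon_{s+1}\circ\varepsilon_s=0$ and $\Ext^2(N_s,N_{s+t})=0$ for all $s$ and all $t\geq3$. Then a realization exists.
\item Let $T,T'$ realize $(N_s,\varepsilon_s)_s$ and $(N'_s,\varepsilon'_s)_s$. Suppose that $\Ext^m(N_s,N'_{s+t})=0$ for $m\in\{0,1\}$ and $t>m$. Then any maps $f_s:N_s\rightarrow N'_s$ with $f_{s+1}\circ\varepsilon_s=\varepsilon'_s\circ f_s$ come from a unique filtered map $T\rightarrow T'$.
\end{enumerate}
\end{lemm}

\begin{proof}
We use descending induction on $s$.

(i) Suppose that $\Fil^{s+1}$ has been constructed. The obstruction to lifting $\varepsilon_s$ to $\Ext^1(N_s,\Fil^{s+1})$ lies in $\Ext^2(N_s,\Fil^{s+2})$. This group injects into $\Ext^2(N_s,N_{s+2})$, since $\Ext^2(N_s,\Fil^{s+3})=0$. The image of the obstruction is $\pm\varepsilon_{s+1}\circ\varepsilon_s=0$. A lift defines $\Fil^s$.

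(ii) Suppose that $f$ has been constructed on $\Fil^{s+1}T$. It extends to $\Fil^sT$, compatibly with $f_s$, if two classes agree in $\Ext^1(N_s,\Fil^{s+1}T')$: the push-out of $\Fil^sT$ along $f$, and the pull-back of $\Fil^sT'$ along $f_s$. This group injects into $\Ext^1(N_s,N'_{s+1})$, where they agree by assumption. Finally, suppose a filtered map raises the filtration by $t\geq1$. The induced maps $N_s\rightarrow N'_{s+t}$ vanish, so it raises the filtration by $t+1$. Hence it is zero, which proves uniqueness.
\end{proof}

\subsection{Some notation}\label{subsec: notation}

We set $G_m:=\GL_m(K)$. We write $\times$ and $r_{m_1,m_2}$ for normalized induction and Jacquet functors with respect to upper block triangular subgroups. We use the geometric lemma \cite[2.12]{BZ77} and Bernstein's second adjointness \cite[VI.9]{Ren10}. These and the facts recalled below descend from $\mathbb{C}$ to $E$.

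Let $\chi_j:=|\cdot|^{j-(n+1)/2}$ for $1\leq j\leq n$. A smooth representation of finite length has \emph{support} $S\subseteq[1,n]$ if each constituent has cuspidal support $\{\chi_j\}_{j\in S}$, without repetitions. There are no maps and no extensions between representations with different cuspidal supports. Let $\cR_m$ be the category of representations of $G_m$ with support $[1,m]$.

We recall the following from \cite[\S2]{Zel80}. The product $\chi_x\times\cdots\times\chi_y$ is multiplicity free. Its constituents $v_J^{[x,y]}$ are absolutely irreducible and are indexed by the subsets $J\subseteq[x,y-1]$. Its socle is the character $Z[x,y]:=v^{[x,y]}_{[x,y-1]}$ and its cosocle is the twisted Steinberg representation $\St[x,y]:=v_\varnothing^{[x,y]}$. If $\pi_1=v_{J_1}^{[x,e]}$, $\pi_2=v_{J_2}^{[e+1,y]}$ and $J=J_1\cup J_2$, there are exact sequences
\begin{equation}\label{eq: zel}
\begin{gathered}
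0\rightarrow v^{[x,y]}_{J\cup\{e\}}\rightarrow\pi_1\times\pi_2\rightarrow v^{[x,y]}_J\rightarrow0,\\
0\rightarrow v^{[x,y]}_J\rightarrow\pi_2\times\pi_1\rightarrow v^{[x,y]}_{J\cup\{e\}}\rightarrow0.
\end{gathered}
\end{equation}
Irreducible representations supported on disjoint non-adjacent intervals commute under $\times$. We regard $\St[x,y]$ as a subrepresentation of $\chi_y\times\cdots\times\chi_x$. For an empty interval, $Z$ and $\St$ denote the trivial representation of $G_0$. We abbreviate $v_J:=v_J^{[1,n]}$.

By \cite[Th\'eor\`eme 1.3]{Dat06} (see also \cite[Theorem 1]{Or05}), in the smooth category we have
\begin{equation}\label{eq: dat}
\Ext^m_{\mathrm{PGL}_n(K)}(v_J,v_{J'})=\begin{cases}E&\text{if }m=|J\cup J'|-|J\cap J'|,\\0&\text{otherwise.}\end{cases}
\end{equation}
Moreover, the product of two non-zero classes is non-zero whenever the group it lies in is non-zero.

Let $V=K^n$, let $X$ be the projective space of lines in $V\otimes_KE$, and let $A:=\Gamma(X,\cD_X)$. The map $U(\fg)\rightarrow A$ is surjective. We denote its kernel by $\fa$. Quasi-coherent $\cD_X$-modules have no higher cohomology, and global sections identify them with $A$-modules \cite[\S1.6]{HTT08}. For a non-zero subspace $W\subseteq V$ put
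$$\Lambda_W:=H^{n-\dim W}_{\bP(W)}(X,\cO_X).$$
This is the $A$-module attached to the $\cD$-module direct image of $\cO_{\bP(W)}$. For $1\leq k\leq n$, let $W_k$ be spanned by the first $k$ basis vectors, let $P_k$ be its stabilizer, and let $L_k=G_k\times G_{n-k}$. We put
$$\Lambda_k:=\Lambda_{W_k}\in\cO^{\fp_k}_{\rm alg},\qquad M_k(\sigma):=\bF_{P_k}(\Lambda_k,\sigma).$$
For $1\leq a\leq b\leq n$ and $\lambda\in\cR_{a-1}$ we define the \emph{standard module}
\begin{equation}\label{eq: standard}
I_{a,b}(\lambda):=M_{b-a+1}\big(Z[a,b]\boxtimes(\St[b+1,n]\times\lambda)\big).
\end{equation}
It is exact and contravariant in $\lambda$. We call $a+b$ its \emph{weight}. If $a=1$ and $\lambda=E$ we write $I_{1,b}$. Note that $I_{1,n}$ is the trivial module.

The next theorem is \cite[Theorem 1]{Or08} for the structure sheaf, a case first treated in \cite{Po04}. To compare notation, observe that $I_{1,b}$ is dual to $\mathcal{F}_{P_b}^G(\Lambda_b,1\boxtimes\St_{n-b})$, where $\St_{n-b}$ is the untwisted Steinberg representation.

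\begin{theo}[Pohlkamp, Orlik]\label{theo: orlik}
The $D(G)$-module $\Omega^0$ has a finite decreasing filtration whose non-zero graded pieces are $\gr^{1+b}\Omega^0\cong I_{1,b}$ for $1\leq b\leq n$.
\end{theo}

\section{A de Rham functor}\label{sec: DR}

The purpose of this section is to compute de Rham cohomology on $X$ by a complex of exact functors that preserve $\cC$. Let $\cC_X\subseteq\cC$ be the full subcategory of modules killed by $\fa$. It contains $\Omega^0$, on which $\fg$ acts by vector fields. For an $A$-module $M=\Gamma(X,\mathcal{M})$ put
$$H^m_{\rm dR}(M):=H^{m+n-1}(X,\Omega_X^\bullet\otimes_{\cO_X}\mathcal{M}).$$

\begin{prop}\label{prop: DR}
There is an exact functor $\DR$ from $\cC_X$ to bounded complexes in $\cC$ with the following properties, where $\sH^m:=H^m\circ\DR$.
\begin{enumerate}
\item There is a quasi-isomorphism $\Omega^\bullet[n-1]\rightarrow\DR(\Omega^0)$ of complexes in $\cC$.
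\item If $M\in\cO^\fp_{\rm alg}$ is killed by $\fa$, then $\bF_P(M,\sigma)\in\cC_X$ and
$$\sH^m(\bF_P(M,\sigma))\cong H^m_{\rm dR}(M)\otimes(i_L^G\sigma)^\vee .$$
This is functorial in $M$ and $\sigma$, and compatible with the connecting maps of short exact sequences in $M$.
\item If the centre of $G$ acts trivially on $N$, then it acts trivially on $\DR(N)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal{K}^m:=\bigwedge^mV^\vee\otimes\cO_X(-m)$ be the sheaf of scale invariant $m$-forms on $V\setminus\{0\}$. Exterior differentiation $d$ and contraction $\iota$ with the Euler field anticommute on $\mathcal{K}^\bullet$, by Cartan's formula. For each $j$ we have the Koszul resolution
\begin{equation}\label{eq: koszul}
0\rightarrow\Omega^j_X\rightarrow\mathcal{K}^j\xrightarrow{\iota}\mathcal{K}^{j-1}\xrightarrow{\iota}\cdots\xrightarrow{\iota}\mathcal{K}^0\rightarrow0.
\end{equation}
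Place $\mathcal{K}^{j-l}$ in bidegree $(j,l)$ for $0\leq l\leq j\leq n-1$. With $d$ and $\iota$ this is a double complex. Let $(\mathcal{B}^\bullet,\partial)$ be its total complex. It is a complex of homogeneous vector bundles and equivariant differential operators, and it receives a map from $\Omega_X^\bullet$.

Let $(e_j)$ be the standard basis of $V$ and $(x_j)$ the dual basis. Consider the equivariant differential operators
$$\cO_X(-m)\rightarrow V\otimes\cO_X(1-m)\rightarrow\cO_X(-m),\qquad f\mapsto\sum e_j\otimes x_jf,\qquad\sum e_j\otimes f_j\mapsto\sum\frac{\partial f_j}{\partial x_j}.$$
Their composite is multiplication by $n-m$. So, for $0\leq m\leq n-1$, the bundle $\mathcal{K}^m$ is a retract of $\bigwedge^mV^\vee\otimes V^{\otimes m}\otimes\cO_X$ by such operators. We obtain algebraic representations $F_j$ of $\mathrm{PGL}_n$ and equivariant differential operators
$$s_j:\mathcal{B}^j\rightarrow F_j\otimes\cO_X,\qquad t_j:F_j\otimes\cO_X\rightarrow\mathcal{B}^j,\qquad t_js_j=1.$$
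They give $G$-invariant elements
$$\eta_j:=s_jt_j\in\mathrm{End}(F_j)\otimes A,\qquad\theta_j:=s_{j+1}\partial t_j\in\Hom_E(F_j,F_{j+1})\otimes A.$$
For an $A$-module $N$, let $\DR(N)$ be the complex with terms $\eta_j(F_j\otimes N)$ and differentials $\theta_j$, shifted by $[n-1]$. This is exact in $N$ because the $\eta_j$ are idempotent. If $N\in\cC_X$, then $\eta_j$ and $\theta_j$ are continuous and $G$-equivariant, hence $D(G)$-linear. So $\DR(N)$ is a complex in $\cC$, and (iii) holds.

By construction $\DR(\Omega^0)$ is the complex of sections of $\mathcal{B}^\bullet[n-1]$ over $\bH_E$. The sequences (\ref{eq: koszul}) stay exact on sections because $\bH$ is Stein. This proves (i).

For $M=\Gamma(X,\mathcal{M})$ we have $\DR(M)=\Gamma(X,\mathcal{B}^\bullet\otimes\mathcal{M})[n-1]$. The sheaf $\mathcal{B}^j\otimes\mathcal{M}$ is a retract of $F_j\otimes\mathcal{M}$, so it has no higher cohomology. The sequences (\ref{eq: koszul}) are locally split, so $\Omega^\bullet_X\otimes\mathcal{M}\rightarrow\mathcal{B}^\bullet\otimes\mathcal{M}$ is a quasi-isomorphism. Hence $H^m(\DR(M))=H^m_{\rm dR}(M)$. The diagonal action of $\fg$ is by Lie derivatives, so it is trivial on this cohomology.

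Now let $M$ be as in (ii). The ideal $\fa$ is $G$-stable, so it kills $\bF_P(M,\sigma)$ by (\ref{eq: symbols}) and density. The isomorphisms (\ref{eq: tensor}) commute with $\eta_j$ and $\theta_j$. Indeed, by equivariance and density it is enough to check this on the forms $[1,v\otimes m,\xi]$, where it follows from (\ref{eq: symbols}). Therefore $\DR(\bF_P(M,\sigma))\cong\bF_P(\DR(M),\sigma)$, where $\DR(M)$ is a complex in $\cO^\fp_{\rm alg}$. Now (ii) follows from (F1) and (F2).
\end{proof}

We have $H^m_{\rm dR}(\Lambda_k)=H_{\rm dR}^{m+k-1}(\bP^{k-1})$. Consequently
\begin{equation}\label{eq: H standard}
\sH^m(I_{a,b}(\lambda))\cong\begin{cases}(Z[a,b]\times\St[b+1,n]\times\lambda)^\vee&\text{if }|m|\leq b-a\text{ and }m\equiv b-a\bmod2,\\0&\text{otherwise.}\end{cases}
\end{equation}

\section{Computations of $\Ext$ I}\label{sec: ext I}

In this section we bound the $\Ext$-groups between standard modules. The result is Proposition \ref{prop: bound}. We begin with the Lie algebra.

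\begin{lemm}\label{lemm: lie}
The module $\Lambda_k$ has a finite resolution $C_\bullet\rightarrow\Lambda_k$ by finite direct sums of generalized Verma modules in $\cO_{\rm alg}^{\fp_k}$ with the following property. Let $0\neq W\subseteq V$, and put $u:=\dim(W\cap W_k)$ and $t:=k+\dim W-2u$.
\begin{enumerate}
\item We have $\Ext^l_{U(\fg)}(C_j,\Lambda_W)=0$ if $u=0$ or if $j+l<t$.
\item We have $\sum_{j+l=t}\dim\Ext^l_{U(\fg)}(C_j,\Lambda_W)\leq1$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $Y$ be the variety of complete flags, and let $f$ be the dimension of the fibres of the projection $Y\rightarrow X$. Let $U_0$ be the quotient of $U(\fg)$ at the infinitesimal character of the trivial module. By \cite{BB81}, $U_0$-modules are the same as quasi-coherent $\cD_Y$-modules. Let $Y_W$ be the preimage of $\bP(W)$. It is smooth and irreducible of dimension $f+\dim W-1$, and $\Lambda_W$ corresponds to the direct image of $\cO_{Y_W}$.

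The variety $Y_{W_k}$ is a finite union of $P_k$-orbits $O$. Each inclusion $j_O:O\rightarrow Y$ is affine. This can be checked after pull-back to $\GL_n$, where $j_O$ becomes a pull-back of the inclusion of a Schubert cell in a Grassmannian. So $j_{O!}\cO_O$ is a $\cD_Y$-module. Filtering $Y_{W_k}$ by the codimension of orbits gives a resolution of $\Lambda_k$ with
$$C_j=\bigoplus_{\mathrm{codim}(O,Y_{W_k})=j}\Gamma(Y,j_{O!}\cO_O).$$
Let $O'$ be the open Schubert cell in $O$. Then $\Gamma(Y,j_{O'!}\cO_{O'})$ is a Verma module \cite[\S12.3]{HTT08}. For a $P_k$-equivariant $\cD_Y$-module $\mathcal{M}$, the cohomology sheaves of $j_O^!\mathcal{M}$ are sums of copies of $\cO_O$, since stabilizers are connected. Hence $j_{O!}\cO_O$ and $j_{O'!}\cO_{O'}$ have the same maps to $\mathcal{M}$. So $\Gamma(Y,j_{O!}\cO_O)$ is the largest quotient of this Verma module in $\cO^{\fp_k}_{\rm alg}$, which is a generalized Verma module.

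To compute dimensions we extend scalars to $\mathbb{C}$. The Riemann--Hilbert correspondence and adjunction give
$$\Ext^l_{U_0}\big(\Gamma(Y,j_{O!}\cO_O),\Lambda_W\big)\cong H^{\rm BM}_{\dim O+\dim Y_W-l}(O\cap Y_W).$$
If $u=0$, the intersection is empty. Otherwise the sets $O\cap Y_W$ partition the irreducible variety $Y_{W\cap W_k}$, which has dimension $f+u-1$. For $O$ of codimension $j$ we have
$$\dim O+\dim Y_W-l=2(f+u-1)+t-(j+l).$$
So the group vanishes if $j+l<t$. If $j+l=t$, it is non-zero only for the orbit containing the generic point of $Y_{W\cap W_k}$, and then it has dimension one.

Finally, $U(\fg)$ is free over its centre, which is a polynomial ring in $n$ variables. Change of rings gives a spectral sequence
$$\Ext^l_{U_0}(C_j,\Lambda_W)\otimes\textstyle\bigwedge^rE^n\Rightarrow\Ext_{U(\fg)}^{l+r}(C_j,\Lambda_W),$$
which transfers both assertions from $U_0$ to $U(\fg)$.
\end{proof}

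Fix $1\leq k,k'\leq n$. The $P_k$-orbits on $G/P_{k'}$ are indexed by $u=\dim(W\cap W_k)$. We choose a coordinate subspace $W^u$ in each orbit. For a smooth representation $\sigma'$ of $L_{k'}$, the orbits define a $P_k$-stable filtration of $i_{L_{k'}}^G\sigma'$. Let $J_u(\sigma')$ be the normalized Jacquet module of the piece indexed by $u$. By the geometric lemma, $J_u(\sigma')$ is obtained in three steps:
\begin{itemize}
\item take the Jacquet module of $\sigma'$ for $(G_u\times G_{k'-u})\times(G_{k-u}\times G_{n-k-k'+u})$;
\item exchange the two middle factors;
\item induce to $L_k$.
\end{itemize}

\begin{lemm}\label{lemm: geometric}
Let $C=U(\fg)\otimes_{U(\fp_k)}F$, with $F$ a finite dimensional algebraic representation of $L_k$. Let $\sigma,\sigma'$ be smooth representations of $L_k,L_{k'}$ of finite length. Then
$$\dim\Ext^m\big(\bF_{P_k}(C,\sigma),M_{k'}(\sigma')\big)\leq\sum_u\sum_{l+r=m}\dim\Ext^l_{U(\fg)}(C,\Lambda_{W^u})\cdot\dim\Ext^r_{L_k}(J_u(\sigma'),\sigma),$$
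where the last groups are taken in the smooth category.
\end{lemm}

\begin{proof}
Write $P=P_k$, $\tau=\sigma\delta_P^{1/2}$ and $\Pi=\mathcal{F}^G_{P_{k'}}(\Lambda_{k'},\sigma'\delta_{P_{k'}}^{1/2})$. Let $D^\infty(P)$ be the algebra of compactly supported smooth distributions on $P$. We use two results of Schneider and Teitelbaum \cite[\S6 and \S3]{ST05}, in the form recalled in \cite[\S4.5]{BQ24}. The first is Shapiro's lemma. With (F3), it identifies the group on the left with $\Ext^m_{D(P)}(\tau^\vee,F^\vee\otimes\Pi^\vee)$. The second is the spectral sequence
\begin{equation}\label{eq: ST}
\Ext^r_{D^\infty(P)}\big(\tau^\vee,H^l(\fp,F^\vee\otimes\Pi^\vee)\big)\Rightarrow\Ext^{r+l}_{D(P)}(\tau^\vee,F^\vee\otimes\Pi^\vee).
\end{equation}
Let $(Q_\bullet,\partial)$ be the Chevalley--Eilenberg complex $\bigwedge^\bullet\fp\otimes F\otimes\Pi$. Let $H_l$ be its homology, taken without any topology.

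\emph{Step 1: $H_l$ is a smooth representation of $P$.} Let $z$ be a cycle and let $x$ lie in the $K$-Lie algebra of $P$. Then $xz=\partial w$ with $w=\pm x\wedge z$. For small $c\in K$, local analyticity gives
$$\exp(cx)z-z=\partial\Big(\sum_{j\geq1}\frac{c^j}{j!}x^{j-1}w\Big).$$
Letting $x$ run through a basis, we see that an open subgroup fixes the class of $z$.

\emph{Step 2: stalks.} The space $\Pi$ is the space of sections of a sheaf of $\fg$-modules on the profinite set $G/P_{k'}$. Global sections are exact on such a set. So $H_l$ is the space of sections of a $P$-equivariant sheaf, whose stalks are computed from the stalks of $\Pi$.

Let $W=W^u$ and $\Lambda=\Lambda_W$. Let $\Lambda^*$ be its algebraic dual. Evaluation identifies the stalk of $\Pi$ at $W$ with $\Lambda^\dagger\otimes\sigma'_W$. Here $\sigma'_W$ is the stalk of $i_{L_{k'}}^G\sigma'$, and $\Lambda^\dagger\subseteq\Lambda^*$ is defined as follows. Write $\Lambda$ as a quotient of $U(\overline{\mathfrak{n}})\otimes F'$, where $F'$ is a finite dimensional generating subspace stable under the stabilizer of $W$, and $\overline{\mathfrak{n}}$ is the abelian nilradical opposite to this stabilizer. Then $\Lambda^*$ is a space of $F'^\vee$-valued formal power series on $\overline{\mathfrak{n}}$, and $\Lambda^\dagger$ consists of those which converge near $0$.

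Let $h\in\fp$ be the diagonal projector onto $W$. It acts by $-1$ on $\overline{\mathfrak{n}}$. Hence $\bigwedge^\bullet\fp\otimes F\otimes\Lambda^*$ is a product of finite dimensional eigenspaces of $h$. The eigenvalues are integers, and those occurring in Taylor degree $j$ differ from $j$ by a bounded amount. The inverses of the non-zero ones have $p$-adic absolute value of at most polynomial growth in $j$. So dividing by them preserves convergence near $0$.

It follows that the complexes $\bigwedge^\bullet\fp\otimes F\otimes\Lambda^\dagger$ and $\bigwedge^\bullet\fp\otimes F\otimes\Lambda^*$ both decompose as $\ker h\oplus\mathrm{im}\,h$. They have the same finite dimensional $\ker h$, and $h$ is invertible on $\mathrm{im}\,h$. Since $h$ is homotopic to zero, we obtain finite dimensional spaces
$$H_l(\fp,F\otimes\Lambda^\dagger)=H_l(\fp,F\otimes\Lambda^*)=\Ext^l_{U(\fg)}(C,\Lambda)^\vee.$$
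The stabilizer of $W$ in $P$ is the group of points of a connected algebraic group. It acts algebraically on this space and its Lie algebra acts trivially. So it acts trivially.

A smooth equivariant sheaf on an orbit is determined by its stalk \cite[2.23]{BZ76}. Thus $H_l$ has a finite $P$-stable filtration indexed by $u$, whose $u$-th piece is the tensor product of $\Ext^l_{U(\fg)}(C,\Lambda_{W^u})^\vee$ with the $u$-th piece of $i^G_{L_{k'}}\sigma'$. In particular $H_l$ has countable dimension.

\emph{Step 3: duality.} The terms of $Q_\bullet$ and their closed subspaces of cycles $Z_l$ are of compact type. Choose an algebraic complement $S$ to the boundaries in $Z_l$, with its finest locally convex topology. By Step 2, $S$ is of compact type. The continuous bijection $(Q_{l+1}/Z_{l+1})\oplus S\rightarrow Z_l$ is a homeomorphism by the open mapping theorem \cite[Proposition 8.8]{Sch02}. So the differentials are strict with closed image, and $H_l$ has its finest locally convex topology. By the Hahn--Banach theorem,
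$$H^l(\fp,F^\vee\otimes\Pi^\vee)\cong H_l^\vee.$$

For any smooth representation $\rho$ of $P$ we have
\begin{equation}\label{eq: smooth dual}
\Ext^r_{D^\infty(P)}(\tau^\vee,\rho^\vee)\cong\Ext_P^r(\rho,\tau).
\end{equation}
To see this, resolve $\rho$ by direct sums of the projective representations $\text{c-Ind}_{P'}^P1$, with $P'$ compact open. Maps into the dual of $\text{c-Ind}_{P'}^P1$ are linear forms on the image of the idempotent of $P'$. So the dual complex is an injective resolution of $\rho^\vee$. Since $\tau$ is admissible, applying $\Hom_{D^\infty(P)}(\tau^\vee,-)$ to it gives the complex which computes $\Ext^r_P(\rho,\tau)$.

The Jacquet functor is exact and left adjoint to inflation. So the lemma follows from (\ref{eq: ST}), (\ref{eq: smooth dual}) and the filtration of Step 2.
\end{proof}

\begin{prop}\label{prop: bound}
Let $N=I_{a,b}(\lambda)$ and $N'=I_{a',b'}(\lambda')$, and put $t:=(a'+b')-(a+b)$.
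\begin{enumerate}
\item Unless $a\leq a'\leq b\leq b'$, we have $\Ext^m(N,N')=0$ for all $m$.
\item We have $\Ext^m(N,N')=0$ for $m<t$.
\item Suppose that $a\leq a'\leq b\leq b'$. Then
$$\dim\Ext^t(N,N')\leq\dim\Hom_{G_{a'-1}}(\lambda',Z[a,a'-1]\times\lambda),$$
and $\Ext^t(N,N')=0$ if $b'\geq b+2$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $N=M_k(\sigma)$ and $N'=M_{k'}(\sigma')$ as in (\ref{eq: standard}). By (F1), $\bF_{P_k}(C_\bullet,\sigma)$ resolves $N$. So Lemma \ref{lemm: geometric} gives
\begin{equation}\label{eq: total bound}
\dim\Ext^m(N,N')\leq\sum_{u\geq1}\ \sum_{j+l+r=m}\dim\Ext^l_{U(\fg)}(C_j,\Lambda_{W^u})\cdot\dim\Ext^r_{L_k}(J_u(\sigma'),\sigma).
\end{equation}
The term $u=0$ is absent by Lemma \ref{lemm: lie}.

We apply second adjointness to the induction from $G_u\times G_{k-u}$ to $G_k$ which occurs in $J_u(\sigma')$. On one side we have
$$r_{u,k'-u}Z[a',b']=Z[a',a'+u-1]\boxtimes Z[a'+u,b'].$$
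On the other side, the Jacquet module of $Z[a,b]$ for the opposite parabolic is
$$Z[b-u+1,b]\boxtimes Z[a,b-u].$$
Comparing the central characters of $G_u$, we see that all $\Ext^r_{L_k}(J_u(\sigma'),\sigma)$ vanish unless $u=b-a'+1$. Since $1\leq u\leq\min(k,k')$, this forces $a\leq a'\leq b\leq b'$, which proves (i). For this value of $u$ we have $k+k'-2u=t$. So Lemma \ref{lemm: lie} and (\ref{eq: total bound}) give (ii), and also
$$\dim\Ext^t(N,N')\leq\dim\Hom_{L_k}(J_u(\sigma'),\sigma).$$

To compute the last space, use second adjointness as above and then Frobenius reciprocity for $\St[b+1,n]\times\lambda$. After removing the common character of $G_u$, the target becomes
$$Z[a,a'-1]\boxtimes\St[b+1,n]\boxtimes\lambda.$$
The supports of its first and third factors together make up the support of $\lambda'$. So only one term of the geometric lemma can map to it, namely the term in which $Z[b+1,b']$ and $\St[b'+1,n]$ go entirely into the middle factor. Hence $\Hom_{L_k}(J_u(\sigma'),\sigma)$ is isomorphic to
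$$\Hom\big(Z[b+1,b']\times\St[b'+1,n],\St[b+1,n]\big)\otimes\Hom\big(r_{a'-a,a-1}\lambda',Z[a,a'-1]\boxtimes\lambda\big).$$
By (\ref{eq: zel}), the first factor has dimension one if $b'\leq b+1$ and is zero otherwise. The second factor is $\Hom(\lambda',Z[a,a'-1]\times\lambda)$. This proves (iii).
\end{proof}

\section{Computations of $\Ext$ II}\label{sec: ext II}

We now construct extensions between standard modules and compute their products. A \emph{weighted module} is a $D(G)$-module with a finite decreasing filtration such that each $\gr^s$ is a finite direct sum of standard modules of weight $s$. By Proposition \ref{prop: bound}(ii), the $\Ext$-vanishing hypotheses of Lemma \ref{lemm: glue} always hold for such graded pieces.

\begin{lemm}\label{lemm: weighted}
A weighted module $T$ lies in $\cC_X$, and the centre of $G$ acts trivially on it.
\end{lemm}

\begin{proof}
Both assertions hold for standard modules, and $T\in\cC$. We first argue as in \cite[Lemma 3.1]{BD20}. Let $z$ lie in the centre of $G$ or in the centre of $U(\fg)$. Then $z$ is central in $D(G)$ \cite[Proposition 3.7]{ST02a}. On each $\gr^sT$ it acts by the scalar by which it acts on the trivial module. By the uniqueness in Lemma \ref{lemm: glue}(ii), it acts on $T$ by this scalar. So the centre of $G$ acts trivially, and $T$ is a module over the algebra $U_0$ from the proof of Lemma \ref{lemm: lie}.

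It remains to see that $A$-modules are stable under extensions of $U_0$-modules. Let $\varpi:Y\rightarrow X$ be the projection. Under localization on $Y$, the $A$-modules correspond to the pull-backs $\varpi^*\mathcal{M}$. Consider an extension $0\rightarrow\varpi^*\mathcal{M}'\rightarrow\mathcal{E}\rightarrow\varpi^*\mathcal{M}\rightarrow0$ of quasi-coherent $\cD_Y$-modules. The map $\varpi$ is Zariski locally trivial, and its fibre has $H^0_{\rm dR}=E$ and $H^1_{\rm dR}=0$. So relative de Rham cohomology in degree $0$ gives an exact sequence $0\rightarrow\mathcal{M}'\rightarrow\mathcal{E}_0\rightarrow\mathcal{M}\rightarrow0$ of $\cD_X$-modules. The natural map $\varpi^*\mathcal{E}_0\rightarrow\mathcal{E}$ is an isomorphism by the five lemma.
\end{proof}

Let $1\leq k<n$ and $Q=P_k\cap P_{k+1}$. Take the $*$- and $!$-direct images to $X$ of the structure sheaf of the affine space $\bP(W_{k+1})\setminus\bP(W_k)$. They give exact sequences of $A$-modules in $\cO^{\mathfrak{q}}_{\rm alg}$
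\begin{equation}\label{eq: cells}
0\rightarrow\Lambda_{k+1}\rightarrow\nabla\rightarrow\Lambda_k\rightarrow0,\qquad0\rightarrow\Lambda_k\rightarrow\Delta\rightarrow\Lambda_{k+1}\rightarrow0.
\end{equation}
The de Rham cohomology of $\nabla$ is concentrated in degree $-k$, and that of $\Delta$ in degree $k$. Hence each connecting map on $H^\bullet_{\rm dR}$ in (\ref{eq: cells}) is bijective whenever its source and target are both non-zero.

Apply $\bF_Q(-,\sigma_1\boxtimes\chi\boxtimes\sigma_3)$, where the three factors are representations of $G_k$, $G_1$ and $G_{n-k-1}$. By (F2) we get classes
\begin{align*}
e^+&\in\Ext^1\big(M_k(\sigma_1\boxtimes(\chi\times\sigma_3)),\ M_{k+1}((\sigma_1\times\chi)\boxtimes\sigma_3)\big),\\
e^-&\in\Ext^1\big(M_{k+1}((\sigma_1\times\chi)\boxtimes\sigma_3),\ M_k(\sigma_1\boxtimes(\chi\times\sigma_3))\big).
\end{align*}

Let $a\leq b<n$ and $\lambda\in\cR_{a-1}$. Take $e^+$ for
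$$(\sigma_1,\chi,\sigma_3)=(Z[a,b],\ \chi_{b+1},\ \St[b+2,n]\times\lambda).$$
Pull it back along the map induced by $\chi_{b+1}\times\St[b+2,n]\twoheadrightarrow\St[b+1,n]$. Push it out along the map induced by $Z[a,b+1]\hookrightarrow Z[a,b]\times\chi_{b+1}$. This defines
$$\beta=\beta_{a,b}\in\Ext^1\big(I_{a,b}(\lambda),I_{a,b+1}(\lambda)\big).$$

Let $a<b\leq n$, $\lambda\in\cR_{a-1}$, $\lambda'\in\cR_a$ and $\phi:\lambda'\rightarrow\chi_a\times\lambda$. Take $e^-$ for
$$(\sigma_1,\chi,\sigma_3)=(Z[a+1,b],\ \chi_a,\ \St[b+1,n]\times\lambda).$$
Pull it back along the map induced by $Z[a+1,b]\times\chi_a\twoheadrightarrow Z[a,b]$. Push it out along the map induced by
$$\St[b+1,n]\times\lambda'\xrightarrow{1\times\phi}\St[b+1,n]\times\chi_a\times\lambda\cong\chi_a\times\St[b+1,n]\times\lambda,$$
where the first two factors commute because $a<b$. This defines a class
$$\alpha_{a,b}(\phi)\in\Ext^1\big(I_{a,b}(\lambda),I_{a+1,b}(\lambda')\big),$$
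which is linear in $\phi$. We fix the auxiliary maps in these constructions once and for all, independently of $\lambda$ and $\lambda'$. Then $\beta$ is natural in $\lambda$, and $\alpha_{a,b}(\phi)$ is natural in the triple $(\lambda,\lambda',\phi)$.

By Lemma \ref{lemm: weighted}, these classes induce connecting maps on $\sH^\bullet$, which we denote by a lower star. We say that a map is a \emph{$J$-isomorphism} if $v_J^\vee$ is a constituent of neither its kernel nor its cokernel.

\begin{lemm}\label{lemm: connecting}
Consider the connecting maps $\sH^m\rightarrow\sH^{m+1}$ in any degree where their source and target are both non-zero.
\begin{enumerate}
\item The map $(\beta_{a,b})_*$ is a $J$-isomorphism if $b\in J$ and $b+1\notin J$.
\item We have $\alpha_{a,b}(\phi)_*=(Z[a+1,b]\times\St[b+1,n]\times\phi)^\vee\circ\gamma$, where $\gamma$ is a $J$-isomorphism if $a\in J$.
\end{enumerate}
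\end{lemm}

\begin{proof}
By Proposition \ref{prop: DR}(ii), $e^\pm_*$ is bijective in these degrees. The maps used to pull back and to push out induce the transposes of the corresponding maps of smooth inductions. We read off their kernels and cokernels from (\ref{eq: zel}).
\begin{itemize}
\item The kernel coming from $\chi_{b+1}\times\St[b+2,n]\twoheadrightarrow\St[b+1,n]$ only contains $v_J$ with $b+1\in J$.
\item The cokernel coming from $Z[a,b+1]\hookrightarrow Z[a,b]\times\chi_{b+1}$ only contains $v_J$ with $b\notin J$.
\item The kernel coming from $Z[a+1,b]\times\chi_a\twoheadrightarrow Z[a,b]$ only contains $v_J$ with $a\notin J$.
\end{itemize}
Both assertions follow.
\end{proof}

\begin{prop}\label{prop: cup}
Let $a<b<n$, $\lambda\in\cR_{a-1}$ and $\lambda'\in\cR_a$. Then both maps
$$\Hom(\lambda',\chi_a\times\lambda)\xrightarrow{\alpha_{a,b}}\Ext^1\big(I_{a,b}(\lambda),I_{a+1,b}(\lambda')\big)\xrightarrow{\beta\circ}\Ext^2\big(I_{a,b}(\lambda),I_{a+1,b+1}(\lambda')\big)$$
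are bijective. Moreover $\alpha_{a,b+1}(\phi)\circ\beta\neq0$ for every $\phi\neq0$.
\end{prop}

\begin{proof}
By Proposition \ref{prop: bound}(iii), the dimensions of the two $\Ext$-groups are at most the finite dimension of the $\Hom$-space. So it suffices to show that $\beta\circ\alpha_{a,b}(\phi)$ and $\alpha_{a,b+1}(\phi)\circ\beta$ are non-zero when $\phi\neq0$.

Suppose that one of them vanishes. By Lemma \ref{lemm: glue}(i), its two factors are the classes of a weighted module with three graded pieces. This module lies in $\cC_X$ by Lemma \ref{lemm: weighted}. Applying $\DR$, we see that the composite of the two connecting maps is zero.

By (\ref{eq: zel}), there is a set $J$ with $[a,b]\subseteq J$ and $b+1\notin J$ such that $v_J$ occurs in both
$$Z[a+1,b]\times\St[b+1,n]\times\mathrm{im}\,\phi\qquad\text{and}\qquad Z[a+1,b+1]\times\St[b+2,n]\times\mathrm{im}\,\phi.$$
Put $m=a-b$. By (\ref{eq: H standard}), the groups
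$$\sH^m(I_{a,b}(\lambda)),\quad\sH^{m+1}(I_{a+1,b}(\lambda')),\quad\sH^{m+1}(I_{a,b+1}(\lambda)),\quad\sH^{m+2}(I_{a+1,b+1}(\lambda'))$$
are all non-zero. By Lemma \ref{lemm: connecting}, the two maps $\beta_*$ between them are $J$-isomorphisms, and the images of the two maps $\alpha(\phi)_*$ contain $v_J^\vee$. So the image of either composite contains $v_J^\vee$. This is a contradiction.
\end{proof}

\section{Key exact sequences}\label{sec: key}

This section contains the construction of the modules $T^{-i}$. We first identify the extension classes in $\Omega^0$. A weighted module $T$ has a spectral sequence
\begin{equation}\label{eq: weight ss}
\bigoplus_s\sH^m(\gr^sT)\Rightarrow\sH^m(T),
\end{equation}
whose first differential is $(\varepsilon_s)_*:\sH^m(\gr^sT)\rightarrow\sH^{m+1}(\gr^{s+1}T)$. The next lemma is known from \cite{BQ24} and \cite{SS91}. We include a short proof in our normalization.

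\begin{lemm}\label{lemm: omega}
The module $\Omega^0$ is a realization of $(I_{1,b},\beta_{1,b})_b$. Moreover $\sH^{-i}(\Omega^0)\cong v_{[1,i]}^\vee$ for $0\leq i\leq n-1$.
\end{lemm}

\begin{proof}
By Theorem \ref{theo: orlik}, $\Omega^0$ is a weighted module. The space $\Ext^1(I_{1,b},I_{1,b+1})$ has dimension at most one by Proposition \ref{prop: bound}, and $\beta_{1,b}\neq0$ by Lemma \ref{lemm: connecting}. So the classes of $\Omega^0$ have the form $c_b\beta_{1,b}$.

By (\ref{eq: H standard}) and (\ref{eq: zel}), only the $v_{[1,i]}^\vee$ with $0\leq i\leq n-1$ occur in (\ref{eq: weight ss}). The constituent $v_\varnothing^\vee$ occurs once, in $\sH^0(I_{1,1})$. For $i\geq1$, the constituent $v_{[1,i]}^\vee$ occurs once in each non-zero $\sH^m(I_{1,i})$, once in each non-zero $\sH^m(I_{1,i+1})$, and nowhere else.

If $c_i=0$, its copy in $\sH^i(I_{1,i+1})$ survives. This is impossible, since $\Omega^\bullet[n-1]$ has no cohomology in positive degrees. So every $c_i$ is non-zero, and we may rescale the identifications of the graded pieces to make $c_i=1$. By Lemma \ref{lemm: connecting}(i), the only copy that survives is then the one in $\sH^{-i}(I_{1,i+1})$.
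\end{proof}

For $0\leq i<a\leq n$ we set
$$\lambda^i_a:=\St[i+1,a-1]\times Z[1,i]\in\cR_{a-1}.$$
For $a<n$, the inclusion $\St[i+1,a]\subseteq\chi_a\times\St[i+1,a-1]$ gives an injection
$$\phi^i_a:\lambda^i_{a+1}\hookrightarrow\chi_a\times\lambda^i_a.$$
Fix surjections $\chi_{i+1}\times Z[1,i]\twoheadrightarrow Z[1,i+1]$. For $a\geq i+2$ they give maps
$$\kappa^i_a:\lambda^i_a\hookrightarrow\St[i+2,a-1]\times\chi_{i+1}\times Z[1,i]\twoheadrightarrow\lambda_a^{i+1}.$$

\begin{lemm}\label{lemm: smooth koszul}
\begin{enumerate}
\item The space $\Hom(\lambda^i_{a+1},\chi_a\times\lambda^i_a)$ is spanned by $\phi^i_a$.
\item For $i+2\leq a<n$ we have $\phi^{i+1}_a\circ\kappa^i_{a+1}=(\chi_a\times\kappa^i_a)\circ\phi^i_a$.
\item For $a\geq2$, the maps $\kappa^i_a$ form an exact sequence $0\rightarrow\lambda^0_a\rightarrow\lambda^1_a\rightarrow\cdots\rightarrow\lambda_a^{a-1}\rightarrow0$.
\end{enumerate}
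\end{lemm}

\begin{proof}
(i) By the geometric lemma, the part of $r_{1,a-1}\lambda^i_{a+1}$ with first factor $\chi_a$ is $\chi_a\boxtimes\lambda^i_a$. So the space is $\mathrm{End}(\lambda^i_a)$. The two factors of $\lambda^i_a$ are absolutely irreducible and have disjoint supports. Hence their outer tensor product occurs once in the Jacquet module of $\lambda^i_a$, and $\mathrm{End}(\lambda^i_a)=E$.

(ii) Both sides are the inclusion of $\lambda^i_{a+1}$ in $\chi_a\times\St[i+2,a-1]\times\chi_{i+1}\times Z[1,i]$, followed by the fixed surjection on the last two factors.

(iii) Put $w_i:=v^{[1,a-1]}_{[1,i]}$ for $0\leq i\leq a-2$, and $w_{-1}=w_{a-1}=0$. By (\ref{eq: zel}), $\lambda^i_a$ has the subrepresentation $w_{i-1}$ with quotient $w_i$. The kernel of the surjection in the definition of $\kappa_a^i$ only has constituents $v^{[1,a-1]}_J$ with $i\notin J$, and it is zero if $i=0$. So $\kappa^i_a$ does not kill the constituent $w_i$. It kills $w_{i-1}$, which does not occur in $\lambda_a^{i+1}$. Thus $\kappa_a^i$ has kernel $w_{i-1}$ and image $w_i$.
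\end{proof}

For $0\leq i<a\leq b\leq n$ put $N^i_{a,b}:=I_{a,b}(\lambda^i_a)$, and put $N^i_{a,b}:=0$ for all other indices. For $i<a<b$ we define classes $\alpha^i_{a,b}\in\Ext^1(N^i_{a,b},N^i_{a+1,b})$ by descending induction on $b$. We start with $\alpha^i_{a,n}:=\alpha_{a,n}(\phi^i_a)$. For $b<n$, Proposition \ref{prop: cup} gives a unique class $\alpha^i_{a,b}$ such that
\begin{equation}\label{eq: square}
\beta\circ\alpha^i_{a,b}=-\alpha^i_{a,b+1}\circ\beta.
\end{equation}
By Proposition \ref{prop: cup}, Lemma \ref{lemm: smooth koszul}(i) and induction, we have
\begin{equation}\label{eq: nonzero}
\alpha^i_{a,b}\in E^\times\cdot\alpha_{a,b}(\phi^i_a).
\end{equation}
Let $N^i_s:=\bigoplus_{a+b=s}N^i_{a,b}$. Let $\varepsilon^i_s\in\Ext^1(N^i_s,N^i_{s+1})$ be the sum of the classes $\alpha^i_{a,b}$ and $\beta_{a,b}$ with $a+b=s$.

\begin{prop}\label{prop: resolution}
For $0\leq i\leq n-1$, the family $(N^i_s,\varepsilon^i_s)_s$ has a realization $T^{-i}$, unique up to isomorphism. There is an exact sequence in $\cC_X$
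$$0\rightarrow T^{1-n}\rightarrow\cdots\rightarrow T^{-1}\rightarrow T^0\rightarrow\Omega^0\rightarrow0.$$
\end{prop}

\begin{proof}
We check that $\varepsilon^i_{s+1}\circ\varepsilon^i_s=0$. It has three kinds of components with source $N^i_{a,b}$.
\begin{itemize}
\item The component with target $N^i_{a,b+2}$ vanishes by Proposition \ref{prop: bound}(iii).
\item The component with target $N^i_{a+2,b}$ lies in a space of dimension at most $\dim\Hom(\lambda^i_{a+2},Z[a,a+1]\times\lambda^i_a)$. The constituents of $\lambda^i_{a+2}$ have $a\notin J$, and those of $Z[a,a+1]\times\lambda^i_a$ have $a\in J$. So this space is zero.
\item The component with target $N^i_{a+1,b+1}$ vanishes by (\ref{eq: square}) if $a<b$, and by Proposition \ref{prop: bound}(i) if $a=b$.
\end{itemize}
Lemma \ref{lemm: glue} now gives the existence and uniqueness of $T^{-i}$. It lies in $\cC_X$ by Lemma \ref{lemm: weighted}.

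The maps $\kappa^i_a$ induce maps $\partial:N^{i+1}_{a,b}\rightarrow N^i_{a,b}$. They commute with $\beta$ by naturality. We claim that
$$\partial\circ\alpha^{i+1}_{a,b}=\alpha^i_{a,b}\circ\partial\qquad\text{in }\Ext^1(N^{i+1}_{a,b},N^i_{a+1,b})$$
for $i+2\leq a<b$. For $b=n$ this follows from Lemma \ref{lemm: smooth koszul}(ii) and naturality. If the claim holds for $b+1$, then (\ref{eq: square}) gives
$$\beta\circ\partial\circ\alpha^{i+1}_{a,b}=-\partial\circ\alpha^{i+1}_{a,b+1}\circ\beta=-\alpha^i_{a,b+1}\circ\beta\circ\partial=\beta\circ\alpha^i_{a,b}\circ\partial.$$
We may cancel $\beta$ by Proposition \ref{prop: cup}, applied with $(\lambda,\lambda')=(\lambda^{i+1}_a,\lambda^i_{a+1})$. This proves the claim.

By Lemma \ref{lemm: glue}(ii), the maps $\partial$ lift uniquely to filtered maps $T^{-i-1}\rightarrow T^{-i}$. In the same way, by Lemma \ref{lemm: omega}, the projections onto the summands $N^0_{1,b}=I_{1,b}$ lift to a filtered map $T^0\rightarrow\Omega^0$.

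The associated graded of the resulting sequence is a direct sum of sequences indexed by $(a,b)$. For $a\geq2$ the summand is exact by Lemma \ref{lemm: smooth koszul}(iii) and (F1). For $a=1$ it is the identity of $I_{1,b}$. By the uniqueness in Lemma \ref{lemm: glue}(ii), consecutive maps compose to zero. Finally, a complex with a finite filtration is exact if its associated graded is exact.
\end{proof}

\begin{prop}\label{prop: acyclic}
We have $\sH^m(T^{-i})=0$ for $m\neq0$. The module $\sH^0(T^{-i})$ is dual to a smooth representation of $\mathrm{PGL}_n(K)$. For $i=0$ this representation is $v_\varnothing^{\oplus n}$. For $i\geq1$ its constituents are $v_{[1,i-1]}$ and $v_{[1,i]}$, each with multiplicity $n-i$.
\end{prop}

\begin{proof}
We follow each constituent $v_J^\vee$ through the spectral sequence (\ref{eq: weight ss}). Put $J':=J\cap[i+1,n-1]$. By (\ref{eq: H standard}), there are $b-a+1$ degrees $m$ with $\sH^m(N^i_{a,b})\neq0$. In each of them the group is dual to
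$$Z[a,b]\times\St[b+1,n]\times\St[i+1,a-1]\times Z[1,i].$$
By (\ref{eq: zel}), this representation is multiplicity free, and it contains $v_J$ if and only if
$$[1,i-1]\subseteq J\qquad\text{and}\qquad[a,b-1]\subseteq J'\subseteq[a-1,b].$$
So we may assume that $[1,i-1]\subseteq J$ and that $J'$ is an interval.

Suppose that $J'=[x,y]$ is non-empty, and put $r:=y-x+1$. The pairs that contribute are those with $a\in\{x,x+1\}$, $b\in\{y,y+1\}$ and $a\leq b$. So $v_J^\vee$ only occurs in the following part of the first page:
$$\sH^\bullet(N^i_{x,y})\rightarrow\sH^{\bullet+1}(N^i_{x,y+1})\oplus\sH^{\bullet+1}(N^i_{x+1,y})\rightarrow\sH^{\bullet+2}(N^i_{x+1,y+1}).$$
Summed over all degrees, its multiplicities in the three terms are $r$, $(r+1)+(r-1)$ and $r$.

Whenever $\sH^m(N^i_{x,y})$ is non-zero, so is $\sH^{m+1}(N^i_{x,y+1})$. Since $y\in J$ and $y+1\notin J$, Lemma \ref{lemm: connecting}(i) shows that the kernel of the first map does not contain $v_J^\vee$. Whenever $\sH^{m+2}(N^i_{x+1,y+1})$ is non-zero, so is $\sH^{m+1}(N^i_{x,y+1})$. Since $x\in J$ and $\phi^i_x$ is injective, Lemma \ref{lemm: connecting}(ii) and (\ref{eq: nonzero}) show that the cokernel of the second map does not contain $v_J^\vee$. The multiplicity in the middle cohomology is therefore $2r-r-r=0$. So $v_J^\vee$ does not occur on the second page.

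Suppose that $J'=\varnothing$. This means $J=\varnothing$ if $i=0$, and $J\in\{[1,i-1],[1,i]\}$ if $i\geq1$. The pairs that contribute are the $n-i$ pairs with $a=b$. Each contributes one copy of $v_J^\vee$, in degree $0$. Every differential raises the degree by one, so all these copies survive. This proves the vanishing and determines the constituents.

The Lie algebra $\fg$ kills every constituent of $\sH^0(T^{-i})$, so it acts through a nilpotent quotient. Hence $\mathfrak{sl}_n$ acts trivially. The centre of $G$ acts trivially by Lemma \ref{lemm: weighted} and Proposition \ref{prop: DR}(iii). So $\sH^0(T^{-i})$ is killed by $\fg$, and it is dual to a smooth representation of $\mathrm{PGL}_n(K)$ by \cite[Theorem 6.6]{ST03}. For $i=0$ this representation is semisimple by (\ref{eq: dat}).
\end{proof}

\section{Splitting the de Rham complex}\label{sec: splitting}

By a \emph{splitting} of a bounded complex in a derived category, we mean an isomorphism with the direct sum of its shifted cohomology groups which induces the identity on cohomology.

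\begin{theo}\label{theo: main}
For every $n\geq2$ and all finite extensions $\mathbb{Q}_p\subseteq K\subseteq E$, the complex $\Omega^\bullet$ has a splitting in $D^b(\cC)$.
\end{theo}

\begin{proof}
Let $E'/E$ be a finite extension. Restriction of scalars is exact and sends the category $\cC$ for $E'$ to the category $\cC$ for $E$. It makes $\Omega^\bullet$ a direct summand of $\Omega^\bullet\otimes_EE'$, and a direct summand of a split complex is split. So we may assume that $E$ contains the square root fixed in Section \ref{subsec: intro resolution}.

Let $S^\bullet$ be the complex with terms $S^{-i}:=\sH^0(T^{-i})$. Apply the canonical truncation $\tau_{\leq0}$ to each complex $\DR(T^{-i})$. We get maps of bounded complexes in $\cC$
\begin{equation}\label{eq: zigzag}
\Omega^\bullet[n-1]\rightarrow\DR(\Omega^0)\leftarrow\mathrm{Tot}\,\DR(T^\bullet)\leftarrow\mathrm{Tot}\,\tau_{\leq0}\DR(T^\bullet)\rightarrow S^\bullet.
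\end{equation}
They are all quasi-isomorphisms. For the first this is Proposition \ref{prop: DR}(i). For the second it follows from Proposition \ref{prop: resolution} and the exactness of $\DR$. For the last two it follows from Proposition \ref{prop: acyclic}.

Let $B^{-i}\subseteq Z^{-i}\subseteq S^{-i}$ be the boundaries and the cycles. By Lemma \ref{lemm: omega} we have $Z^{-i}/B^{-i}\cong v_{[1,i]}^\vee$. The module $B^{-i}$ is a quotient of $S^{-i-1}$ and a submodule of $S^{-i}$. By Proposition \ref{prop: acyclic}, its only possible constituent is $v_{[1,i]}^\vee$. So $Z^{-i}$ is dual to a smooth representation of $\mathrm{PGL}_n(K)$ of finite length, all of whose constituents are $v_{[1,i]}$. By (\ref{eq: dat}) it is semisimple.

Choose a section of each surjection $Z^{-i}\rightarrow H^{-i}(S^\bullet)$. These sections define a quasi-isomorphism $\bigoplus_iH^{-i}(S^\bullet)[i]\rightarrow S^\bullet$. Together with (\ref{eq: zigzag}), it gives the splitting.
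\end{proof}

\begin{coro}\label{coro: all}
\begin{enumerate}
\item Every splitting of $\Omega^\bullet$ in the bounded derived category of abstract $D(G)$-modules is the image of a splitting in $D^b(\cC)$.
\item For such a splitting and $k<n-1$, consider the composite $\Omega^{n-1}[1-n]\rightarrow\Omega^\bullet\rightarrow H^k(\Omega^\bullet)[-k]$. Its class in $\Ext^{n-1-k}(\Omega^{n-1},H^k(\Omega^\bullet))$ is represented by an exact sequence in $\cC$.
\item For every finite dimensional algebraic representation $F$ of $G$, the complex $F\otimes\Omega^\bullet$ splits in $D^b(\cC)$.
\end{enumerate}
\end{coro}

\begin{proof}
(i) A given splitting differs from that of Theorem \ref{theo: main} by a unipotent automorphism of $\bigoplus_kH^k(\Omega^\bullet)[-k]$. By Lemma \ref{lemm: omega}, its off-diagonal entries lie in the groups $\Ext^r(v_{[1,i]}^\vee,v_{[1,i+r]}^\vee)$ with $r\geq1$. It suffices to lift these entries to $D^b(\cC)$.

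By (\ref{eq: dat}), the smooth groups $\Ext^m_{\mathrm{PGL}_n(K)}(v_{[1,i+r]},v_{[1,i]})$ vanish for $m<r$. We apply the Hochschild--Serre spectral sequence for the centre of $G$, and then (\ref{eq: smooth dual}) and (\ref{eq: ST}) with $P=G$ and $F=E$. In the lowest degree they give isomorphisms
$$\Ext^r_{\mathrm{PGL}_n(K)}(v_{[1,i+r]},v_{[1,i]})\xrightarrow{\sim}\Ext^r_G(v_{[1,i+r]},v_{[1,i]})\xrightarrow{\sim}\Ext^r(v_{[1,i]}^\vee,v_{[1,i+r]}^\vee).$$
By the statement following (\ref{eq: dat}), the first group is spanned by a product of $r$ extensions of length two. Their duals lie in $\cC$, which proves (i).

(ii) By (i), the composite comes from a morphism in $D^b(\cC)$. Morphisms between shifts of objects of $\cC$ are Yoneda extensions in $\cC$.

(iii) Apply the exact endofunctor $F\otimes-$ of $\cC$ to Theorem \ref{theo: main}.
\end{proof}

\end{document}
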